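\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tw}{tw}

\title{Acylindrical hyperbolicity, spherical twists\\ and braid groups of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the group generated by the twists along a finite connected configuration of at least two spherical objects in a Calabi-Yau category of dimension at least~$2$. Assuming that each object is simple in the heart of some bounded t-structure, we prove that this group is acylindrically hyperbolic modulo its center. It follows that, for every isolated hypersurface singularity other than a node, the fundamental group of the discriminant complement has an acylindrically hyperbolic quotient, and hence is SQ-universal. The main tool is a categorical version of the annular subsurface projections of Masur and Minsky, for which we prove the Behrstock inequality with a universal constant.
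\end{abstract}

\section{Introduction}

A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov-hyperbolic space \cite{Osin}. Calvez and Wiest \cite{CW} proved that irreducible Artin-Tits groups of spherical type have this property modulo their center. Their theorem has since been extended to many Artin-Tits groups of infinite type, see for instance \cite{Calvez,CMW,Vaskou}.

The present paper goes in another direction. To any isolated hypersurface singularity $f$ is attached a \emph{braid group} $B_f$, the fundamental group of the complement of the discriminant in the base of a miniversal deformation. The simple singularities give the Artin-Tits groups of types $A$, $D$ and $E$ \cite{Brieskorn}. For a general singularity no Garside structure is available, and there need not be a surface on which $B_f$ acts in a natural way. What remains is an action by spherical twists on a triangulated category. We shall see that this is enough to produce negative curvature.

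Here is the setting; details are in Section~\ref{S:Reminders}. Let $\CC$ be a $d$-Calabi-Yau category, with $d\geqslant2$. A \emph{sphere} is a spherical object of $\CC$, considered up to isomorphism and shift. Each sphere $S$ defines an autoequivalence $T_S$, the \emph{twist} along $S$. We write $h(X,Y)$ for the total dimension of $\Hom^*(X,Y)$. Two spheres \emph{cross} if they are distinct and $h(X,Y)\neq0$. A sphere is \emph{admissible} if it is a simple object in the heart of some bounded t-structure. This holds for every spherical object which is stable for some Bridgeland stability condition.

One thinks of spheres as simple closed curves, and of $h$ as their intersection number. Our first result extends this dictionary to the annular projections of Masur and Minsky \cite{MM2}.

\begin{theorem}\label{T:Twisting}
For each admissible sphere $S$ there is a pseudo-distance $\delta_S$ on the set of spheres crossing $S$. This family is invariant under autoequivalences and has the following properties.
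\begin{itemize}
\item[(a)] $\delta_S(X,T_S^kX)=|k|$ for all $k\in\Z$.
\item[(b)] $h(X,Y)\geqslant(\delta_S(X,Y)-3)\,h(X,S)\,h(S,Y)$.
\item[(c)] Let $A,B$ be crossing admissible spheres, and let $X$ cross $A$. If $\delta_A(B,X)\geqslant6$, then $X$ crosses $B$ and $\delta_B(A,X)\leqslant6$.
\item[(d)] Given spheres $X,Y$, there are at most $2h(X,Y)^2$ admissible spheres $S$ crossing both and satisfying $\delta_S(X,Y)\geqslant12$.
\end{itemize}
\end{theorem}

Part (c) is the analogue of Behrstock's inequality \cite{Behrstock}, and part (d) that of the finiteness axiom of Bestvina, Bromberg and Fujiwara \cite{BBF}.

A \emph{connected configuration} is a set $\Sigma=\{S_1,\dots,S_n\}$ of $n\geqslant2$ admissible spheres whose crossing graph is connected. The hearts may differ from one sphere to another. The \emph{twist group} $G$ of $\Sigma$ is the group generated by the $T_{S_i}$, viewed as permutations of the isomorphism classes of objects of $\CC$.

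\begin{theorem}\label{T:Main}
If $G$ is the twist group of a connected configuration, then $G/Z(G)$ is acylindrically hyperbolic and has no non-trivial finite normal subgroup.
\end{theorem}

No relations among the twists need to be known. The theorem applies, for example, to the twist group of any connected quiver with potential having no loops and at least two vertices. For $2$-spherical configurations of type $A$, $D$ or $E$, the group $G$ is the Artin-Tits group \cite{BT}, and we recover the simply laced case of \cite{CW}. Our principal application is the following.

\begin{theorem}\label{T:Sing}
Let $f$ be an isolated hypersurface singularity, in any number of variables, with Milnor number at least $2$. Then $B_f$ surjects onto an acylindrically hyperbolic group, in which the meridians of the discriminant have infinite order. In particular $B_f$ is SQ-universal, and its space of homogeneous quasimorphisms has infinite dimension.
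\end{theorem}

The quotient is given by the symplectic monodromy on the vanishing cycles, after adding sufficiently many squares to $f$. We do not determine the kernel, so we do not claim that $B_f/Z(B_f)$ itself is acylindrically hyperbolic. Nor do we settle the conjecture of \cite{CW} that the action on the additional length graph is acylindrical; the hyperbolic space used here is a different one.

Several earlier ideas enter the proofs. The comparison between $h$ and intersection numbers is due to Khovanov and Seidel \cite{KS}. Keating \cite{Keating} used lower bounds on $h(T_S^kX,Y)$, related to Theorem~\ref{T:Twisting}(b), to find free groups generated by two twists. Brav and Thomas \cite{BT} detect a twist in the extreme degrees of an object, whereas we use all degrees at once. Products of large powers of twists are treated as in the work of Clay, Leininger and Mangahas \cite{CLM}. Finally, the construction of a hyperbolic metric by counting nested walls follows Genevois \cite{Genevois} and Petyt, Spriano and Zalloum \cite{PSZ}.

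Section~\ref{S:Reminders} collects the background. Theorem~\ref{T:Twisting} is proved in Section~\ref{S:Twisting}. In Section~\ref{S:Lox} we build a hyperbolic space and a loxodromic element. Theorems~\ref{T:Main} and~\ref{T:Sing} are proved in Section~\ref{S:AH}, and Section~\ref{S:Generic} deals with generic elements.

\section{Reminders}\label{S:Reminders}

\subsection{Spherical twists}

Throughout, $\CC$ is the homotopy category of a pretriangulated dg or $A_\infty$ category over a field $\mathbf k$. We assume that $\Hom^*(X,Y)=\bigoplus_i\Hom(X,Y[i])$ always has finite dimension, and that there are bifunctorial isomorphisms
\[
\Hom(X,Y)\cong\Hom(Y,X[d])^\vee
\]
for a fixed $d\geqslant2$. We refer to these as \emph{duality}. They show that $h$ is symmetric. Objects with $h(X,Y)=0$ are called \emph{orthogonal}. Autoequivalences are exact and $\mathbf k$-linear.

An object $S$ is \emph{spherical} if $\Hom^*(S,S)$ is one-dimensional in degrees $0$ and $d$, and zero otherwise. By duality, composition is then a perfect pairing
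\[
\Hom(X,S[d])\otimes\Hom(S,X)\longrightarrow\Hom(S,S[d]).
\]
Seidel and Thomas \cite{ST} constructed an autoequivalence $T_S$ with exact triangles
\begin{gather}
\Hom^*(S,X)\otimes S\longrightarrow X\longrightarrow T_SX\longrightarrow,\label{E:Plus}\\
T_S^{-1}X\longrightarrow X\longrightarrow\Hom^*(X,S)^\vee\otimes S\longrightarrow,\label{E:Minus}
\end{gather}
given by evaluation and coevaluation. The twist fixes the objects orthogonal to $S$, and $\Phi(T_SX)\cong T_{\Phi S}(\Phi X)$ for every autoequivalence $\Phi$. Hence twists along orthogonal spheres commute on objects. Moreover $T_SS\cong S[1-d]$, so
\begin{equation}\label{E:Shift}
\Hom^{i+k(d-1)}(S,T_S^kX)\cong\Hom^i(S,X).
\end{equation}

\subsection{Hearts}

A \emph{heart} $\HH$ will always be the heart of a bounded t-structure on $\CC$ \cite{BBD}. We denote by $H^m$ its cohomology functors and by $\tau_{\leqslant m},\tau_{\geqslant m}$ its truncations. Duality gives
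\begin{equation}\label{E:Dim}
\Hom(\tau_{\geqslant m+d}X,\ \tau_{\leqslant m-1}Y)=0.
\end{equation}
A morphism is a \emph{ghost} if it induces zero on every $H^m$.

We say that $\HH$ is \emph{adapted} to a sphere $S$ if some shift of $S$ is a simple object of $\HH$. We then represent $S$ by that shift. Since $\operatorname{End}(S)=\mathbf k$, the subobjects of $V\otimes S$, for a finite-dimensional vector space $V$, are the objects $W\otimes S$ with $W\subset V$. Autoequivalences carry hearts to hearts, so they preserve admissibility.

\begin{example}\label{Ex:Simple}
\begin{itemize}
\item[(a)] Suppose that spherical objects $S_1,\dots,S_n$ generate $\CC$ as a triangulated category, and that $\Hom^i(S_a,S_b)=0$ for $a\neq b$ and $i\leqslant0$. Then their extension closure is a heart whose simple objects are the $S_a$; see \cite[1.3.13--1.3.14]{BBD} and \cite{KoY}. So they are admissible.
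\item[(b)] A finite quiver with potential and without loops has a $3$-Calabi-Yau category, the finite-dimensional derived category of its complete Ginzburg algebra \cite{KeY}. The vertex simples are as in (a), and two of them cross exactly when they are joined by an arrow.
\item[(c)] For a Bridgeland stability condition with slicing $\mathcal P$, a stable object of phase $\phi$ is simple in the heart $\mathcal P((\phi-1,\phi])$ \cite{Bridgeland}.
\end{itemize}
\end{example}

\subsection{Acylindrical hyperbolicity}

Let a group $\Gamma$ act by isometries on a geodesic hyperbolic space $(E,D)$ with base point $o$. An element $x$ is \emph{loxodromic} if $D(o,x^ko)$ grows linearly in $k$. It is \emph{WPD} \cite{BF} if, for each $\kappa$, there is an $L>0$ such that only finitely many $g\in\Gamma$ move both $o$ and $x^Lo$ by at most $\kappa$. These conditions do not depend on $o$.

By \cite[Theorem 1.2]{Osin}, a group which is not virtually cyclic and has such an action with a loxodromic WPD element is acylindrically hyperbolic. Acylindrically hyperbolic groups are SQ-universal \cite{DGO} and have an infinite-dimensional space of homogeneous quasimorphisms \cite{BF}. Their infinite normal subgroups are again acylindrically hyperbolic \cite[Corollary 1.5]{Osin}.

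We shall also use Lang's theorem \cite{Lang}: if a metric space satisfies Gromov's four-point condition, then its injective hull is a geodesic hyperbolic space. The space embeds isometrically in its hull, and isometric group actions extend to the hull.

\section{Twisting around a sphere}\label{S:Twisting}

Fix an admissible sphere $S$ and an adapted heart $\HH$, and put $T=T_S$. For a sphere $X$ crossing $S$, let
\begin{align*}
q(X)&=\text{the codimension of the ghosts in }\Hom^*(X,S),\\
s(X)&=\text{the codimension of the ghosts in }\Hom^*(S,X).
\end{align*}
As $S$ is simple, a morphism $X\to S[-m]$ which is not a ghost is surjective on $H^m$. Likewise, a morphism $S[-m]\to X$ which is not a ghost is injective on $H^m$. All that follows rests on two identities.

\begin{lemma}\label{L:Key}
For every sphere $X$ crossing $S$,
\[
q(TX)+s(X)=h(S,X)\qquad\text{and}\qquad q(X)\,s(X)=0.
\]
\end{lemma}

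\begin{proof}
Let $V=\Hom^*(S,X)$, and let $\partial\colon TX\to V\otimes S[1]$ be the last arrow of \eqref{E:Plus}. Applying $\Hom^*(-,S)$ to the evaluation gives
\[
\Hom^*(X,S)\longrightarrow V^\vee\otimes\Hom^*(S,S).
\]
The component in $V^\vee\otimes\mathrm{id}_S$ vanishes, because $X$ is indecomposable and is not a shift of $S$. The other component is an isomorphism by duality. Thus every element of $\Hom^*(TX,S)$ is of the form $(\varphi\otimes\mathrm{id}_S)\circ\partial$ for a unique $\varphi\in V^\vee$.

Let $W\subset V$ be the space of ghosts. The kernel of $V^m\otimes S\to H^m(X)$ is $W^m\otimes S$, and this is also the image of $H^{m-1}(\partial)$. Therefore $(\varphi\otimes\mathrm{id}_S)\circ\partial$ is a ghost exactly when $\varphi$ vanishes on $W$. This gives $q(TX)=\dim W=h(S,X)-s(X)$.

Now suppose that $q(X)$ and $s(X)$ are both positive. Composing two non-ghosts, we obtain a morphism $e\colon X\to X[i]$ which factors through a shift of $S$ and is not a ghost. Necessarily $i=0$ or $i=d$. If $i=0$, then $e$ is invertible and $X$ is a shift of $S$, which is excluded.

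So $i=d$. Choose $j$ with $H^j(X)\neq0$. The natural map
\[
\mathbf k\cdot\mathrm{id}_X=\Hom(X,X)\longrightarrow\Hom(\tau_{\leqslant j}X,\tau_{\geqslant j}X)
\]
is injective. Its dual is therefore surjective, which means that $e$ factors through a morphism $\tau_{\geqslant j}X\to(\tau_{\leqslant j}X)[d]$. The source has cohomology in degrees $\geqslant j$ and the target in degrees $\leqslant j-d$. Hence $e$ is a ghost, a contradiction.
\end{proof}

Call $X$ \emph{positive} if $q(X)=h(S,X)$, and \emph{negative} if $s(X)=h(S,X)$.

\begin{lemma}\label{L:Tw}
For each sphere $X$ crossing $S$ there is a unique $\tw(X)\in\frac12\Z$ such that, for all $k\in\Z$,
\begin{align*}
T^kX\text{ is positive}&\iff\tw(X)+k\geqslant1,\\
T^kX\text{ is negative}&\iff\tw(X)+k\leqslant-1.
\end{align*}
In particular $\tw(TX)=\tw(X)+1$.
\end{lemma}

\begin{proof}
Put $r=h(S,X)$, $q_k=q(T^kX)$ and $s_k=s(T^kX)$. By Lemma~\ref{L:Key}, we have $s_k=r-q_{k+1}$, and $q_k>0$ implies $q_{k+1}=r$.

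If an object $Y$ has cohomology in degrees between $a$ and $b$, then $\Hom^*(S,Y)$ lies in degrees between $a$ and $b+d$. So by \eqref{E:Shift}, the cohomology of $T^kX$ cannot stay in a bounded range of degrees, either as $k\to+\infty$ or as $k\to-\infty$.

If all $q_k$ were zero, all the maps $T^kX\to T^{k+1}X$ of \eqref{E:Plus} would be surjective on cohomology. If all $s_k$ were zero, they would all be injective on cohomology. Both are impossible by the previous paragraph. Thus there is a $t$ with $q_k=0$ for $k<t$, with $q_t>0$, and with $q_k=r$ for $k>t$. The required number is $1-t$ if $q_t=r$, and $\frac12-t$ otherwise.
\end{proof}

We write $\tw_S$ or $\tw_{S,\HH}$ when necessary. Passing to the opposite category exchanges $q$ with $s$ and $T$ with $T^{-1}$, so it changes the sign of $\tw$.

The difference of two twisting numbers is detected by a map which does not involve the heart, namely the composition
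\[
c(X,S,Y)\colon\Hom^*(S,Y)\otimes\Hom^*(X,S)\longrightarrow\Hom^*(X,Y).
\]

\begin{proposition}\label{P:Comp}
Let $X,Y$ be spheres crossing $S$.
\begin{itemize}
\item[(a)] If $\tw(X)-\tw(Y)\geqslant3$, then $c(X,S,Y)$ is injective, and
\[
h(X,Y)=h(T^{-1}X,Y)+h(X,S)\,h(S,Y).
\]
\item[(b)] If $\tw(X)-\tw(Y)\leqslant-3$, then $c(X,S,Y)$ is zero.
\end{itemize}
\end{proposition}

\begin{proof}
Applying the same power of $T$ to $X$ and $Y$ does not change the rank of $c(X,S,Y)$.

(a) To prove injectivity, we may thus assume that $X$ is positive and $Y$ is negative. The two factors of the tensor product then embed in $\bigoplus_m\Hom(S,H^mY)$ and $\bigoplus_m\Hom(H^mX,S)$. So it suffices to see that
\[
\Hom(S,Q)\otimes\Hom(P,S)\longrightarrow\Hom(P,Q)
\]
is injective for all $P,Q\in\HH$. This holds because $r$ linearly independent morphisms $P\to S$ define an epimorphism $P\to S^{\oplus r}$. The formula follows by applying $\Hom^*(-,Y)$ to \eqref{E:Minus}.

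(b) We may assume that $X$ is negative and $Y$ is positive. Let $u\colon X\to S[-m]$ and $v\colon S[-m]\to Y$. Since $s(Y)=0$, the morphism $v$ is a ghost, so it factors through $\tau_{\leqslant m-1}Y$.

The image of
\[
\Hom(S[-m-d],\tau_{\leqslant m+d-1}X)\longrightarrow\Hom(S[-m-d],X)
\]
consists of ghosts. As $X$ is negative, this map is zero. By duality, the restriction of $u$ to $\tau_{\leqslant m+d-1}X$ vanishes, so $u$ factors through $\tau_{\geqslant m+d}X$. Now $vu=0$ by \eqref{E:Dim}.
\end{proof}

\begin{corollary}\label{C:Indep}
The values of $\tw_{S,\HH}(X)-\tw_{S,\HH}(Y)$ for two adapted hearts differ by at most $6$.
\end{corollary}

\begin{proof}
Otherwise they differ by at least $13/2$. After replacing $X$ by a suitable $T^kX$, one value is at least $3$ and the other is at most $-3$. But $c(X,S,Y)$ cannot be both injective and zero.
\end{proof}

\begin{definition}
For spheres $X,Y$ crossing $S$, let
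\[
\delta_S(X,Y)=\max_{\HH}\,\bigl|\tw_{S,\HH}(X)-\tw_{S,\HH}(Y)\bigr|,
\]
where $\HH$ runs over the hearts adapted to $S$.
\end{definition}

The maximum exists by Corollary~\ref{C:Indep}. Clearly $\delta_S$ is a pseudo-distance, and $\delta_{\Phi S}(\Phi X,\Phi Y)=\delta_S(X,Y)$ for every autoequivalence $\Phi$. We next show that twists along orthogonal spheres hardly affect it.

\begin{lemma}\label{L:Orth}
Let $C_1,\dots,C_p$ be spheres which are orthogonal to $S$ and to each other. Let $\Phi$ be a product of powers of the $T_{C_j}$. Then $\delta_S(X,\Phi X)\leqslant6$ for every sphere $X$ crossing $S$.
\end{lemma}

\begin{proof}
It suffices to show that $\tw(\Phi^NX)$ is bounded for $N\geqslant0$. Indeed, suppose that $\delta_S(X,\Phi X)>6$. By Corollary~\ref{C:Indep}, the half-integer $\tw(\Phi X)-\tw(X)$ is then non-zero, and has the same sign for all adapted hearts. Computed in $\Phi^{-j}\HH$, it equals $\tw_{S,\HH}(\Phi^{j+1}X)-\tw_{S,\HH}(\Phi^jX)$. Summing over $j$ shows that the sequence is unbounded.

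First let $p=1$ and $C=C_1$. By symmetry we need only consider positive powers. Put $X_N=T_C^NX$, and let $E_N$ be the cone of the composite $X\to X_N$ of the maps in \eqref{E:Plus}. It is an iterated extension of the objects $\Hom^*(C,X_j)\otimes C[1]$, for $0\leqslant j<N$. Thus $E_N$ is orthogonal to $S$. By \eqref{E:Shift} applied to $C$, there is an $a$ such that $H^m(E_N)=0$ for all $m<a$ and all $N\geqslant0$. For each $k$ we have a triangle
\[
T^kX\longrightarrow T^kX_N\longrightarrow E_N\longrightarrow.
\]
Its first arrow induces isomorphisms on $\Hom^*(S,-)$, on $\Hom^*(-,S)$, and on $H^m$ for $m<a$.

Choose $k$ such that $T^kX$ is positive. A non-zero morphism from $T^kX_N$ to a shift of $S$ restricts to a non-ghost on $T^kX$, so it is not a ghost. Hence all $T^kX_N$ are positive. Next choose $k$ so small that $T^kX$ is negative and $\Hom^*(S,T^kX)$ lies in degrees less than $a$. Then all $T^kX_N$ are negative. So $\tw(X_N)$ is bounded, which settles the case $p=1$.

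In general the $T_{C_j}$ commute, and the first case gives $\delta_S(X,\Phi^NX)\leqslant6p$ for all $N$. This is the required boundedness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Twisting}]
(a) follows from Lemma~\ref{L:Tw}.

(b) Exchanging $X$ and $Y$ if necessary, choose a heart with $\tw(X)-\tw(Y)=\delta_S(X,Y)$. We may assume that this number is at least $3$. Then the formula of Proposition~\ref{P:Comp}(a) can be applied $\lfloor\delta_S(X,Y)\rfloor-2$ times in succession, to $X,T^{-1}X,\dots$. This gives the inequality.

(c) Passing to the opposite category if necessary, choose a heart adapted to $A$ for which
\begin{equation}\label{E:Six}
\tw_A(X)-\tw_A(B)\geqslant6.
\end{equation}
Fix an arbitrary heart adapted to $B$. We omit shifts from the notation. Choose non-zero homogeneous morphisms $u\colon X\to A$ and $v\colon A\to B$. By Proposition~\ref{P:Comp}(a) we have $vu\neq0$. Also $X\neq B$ by \eqref{E:Six}, so $X$ crosses $B$. Put $A^\pm=T_B^{\pm3}A$, and choose non-zero homogeneous morphisms $w^\pm\colon B\to A^\pm$.

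By Proposition~\ref{P:Comp}(b) we have $w^+v=0$. So $c(X,B,A^+)$ kills the non-zero tensor $w^+\otimes vu$. Therefore $\tw_B(X)-\tw_B(A^+)<3$, that is,
\[
\tw_B(X)-\tw_B(A)<6.
\]

For the opposite inequality, note that $w^-v\neq0$ by Proposition~\ref{P:Comp}(a). As $A^-\neq A$, it follows that $A^-$ crosses $A$. Let $e\colon A^-\to A$ be the composite of three of the first arrows in \eqref{E:Minus}. Since $v$ factors through the coevaluation, $ve=0$.

We claim that $e\neq0$. Otherwise $A$ would be a summand of the cone of $e$, which is an iterated extension of shifts of $B$. In the heart adapted to $B$, each cohomology object of $A$ would then be an iterated extension of copies of $B$. The highest one would have $B$ as a quotient, and the lowest one would have $B$ as a subobject. This would give $q(A)s(A)\neq0$ with respect to $B$, contrary to Lemma~\ref{L:Key}.

Thus $c(A^-,A,B)$ is not injective, and by \eqref{E:Six},
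\[
\tw_A(A^-)<\tw_A(B)+3\leqslant\tw_A(X)-3.
\]
Hence $c(X,A,A^-)$ is injective, and $w^-vu\neq0$. In particular $c(X,B,A^-)$ is not zero. So $\tw_B(X)-\tw_B(A^-)>-3$, that is,
\[
\tw_B(X)-\tw_B(A)>-6.
\]

(d) Let $\Omega$ be the set of spheres in question. By (b), we have $1\leqslant h(X,Z)\leqslant h(X,Y)$ for all $Z\in\Omega$.

Suppose that $Z,Z'\in\Omega$ cross. If $\delta_Z(X,Z')\geqslant5$, then $h(X,Z')\geqslant2h(X,Z)$ by (b). Otherwise $\delta_Z(Y,Z')\geqslant6$, so $\delta_{Z'}(Y,Z)\leqslant6$ by (c). Then $\delta_{Z'}(X,Z)\geqslant6$, and $h(X,Z)\geqslant2h(X,Z')$. In both cases $h(X,Z)\neq h(X,Z')$. Consequently $\Omega$ is a union of at most $h(X,Y)$ families of pairwise orthogonal spheres.

In such a family, let $Z_1,\dots,Z_p$ be the members which have an adapted heart with $\tw_{Z_j}(X)-\tw_{Z_j}(Y)\geqslant12$. Put $X_0=X$ and $X_j=T_{Z_j}^{-1}X_{j-1}$. By Lemma~\ref{L:Orth}, $\tw_{Z_j}(X_{j-1})-\tw_{Z_j}(Y)\geqslant6$. So Proposition~\ref{P:Comp}(a) gives $h(X_j,Y)<h(X_{j-1},Y)$, and hence $p\leqslant h(X,Y)$. The remaining members are counted by exchanging $X$ and $Y$.
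\end{proof}

\section{Loxodromic elements}\label{S:Lox}

From now on, $\Sigma=\{S_1,\dots,S_n\}$ is a connected configuration and $G$ is its twist group. Let $\OO=G\cdot\Sigma$; this is a set of admissible spheres. Let $\Gamma$ be the image of $G$ in the permutation group of $\OO$. It contains $T_Z$ for every $Z\in\OO$. We shall see in Section~\ref{S:AH} that $\Gamma=G/Z(G)$.

\subsection{Walls}

Every $Z\in\OO$ crosses some member of $\Sigma$. If $Z\in\Sigma$, this follows from connectedness. Otherwise it holds because $Z$ is a non-zero object of the triangulated subcategory generated by $\Sigma$. The same is therefore true with $g\Sigma$ in place of $\Sigma$, for any $g\in\Gamma$.

This allows us to use elements of $\Gamma$ as arguments of $\delta_Z$: an argument $g$ means that we take the maximum over the members of $g\Sigma$ which cross $Z$. The triangle inequality remains valid. Set
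\[
M=3+\max_{a,b}h(S_a,S_b),\qquad\theta=M+6.
\]
Theorem~\ref{T:Twisting}(b) gives $\delta_Z(g,g)\leqslant M$. Together with Theorem~\ref{T:Twisting}(c), this shows that for crossing spheres $A,B\in\OO$,
\begin{equation}\label{E:Behr}
\delta_A(g,B)>\theta\ \Longrightarrow\ \delta_B(g,A)\leqslant\theta.
\end{equation}
By Theorem~\ref{T:Twisting}(d), the set
\[
\Omega(g,g')=\{Z\in\OO\mid\delta_Z(g,g')\geqslant3\theta\}
\]
is finite for all $g,g'\in\Gamma$.

A \emph{chain} is a finite or bi-infinite sequence $(Z_i)$ in $\OO$ in which consecutive terms cross and
\[
\delta_{Z_i}(Z_{i-1},Z_{i+1})\geqslant5\theta
\]
at every interior term $Z_i$. At such a term, \eqref{E:Behr} and the triangle inequality give
\begin{equation}\label{E:Prop}
\delta_{Z_i}(g,Z_{i-1})\leqslant\theta\ \Longrightarrow\ \delta_{Z_{i+1}}(g,Z_i)\leqslant\theta.
\end{equation}
The same holds for the reversed chain.

\begin{definition}
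A \emph{wall} is a finite chain $w=(Z_0,\dots,Z_m)$ such that every sphere of $\OO$ crosses at least one interior term of $w$. Its \emph{sides} are
\[
w^-=\{g\in\Gamma\mid\delta_{Z_1}(g,Z_0)\leqslant\theta\},\qquad
w^+=\{g\in\Gamma\mid\delta_{Z_{m-1}}(g,Z_m)\leqslant\theta\}.
\]
The wall \emph{separates $g$ from $g'$} if $g\in w^-$ and $g'\in w^+$. For two walls, we write $v<w$ if $v^+\cup w^-=\Gamma$.
\end{definition}

By \eqref{E:Prop}, at every interior term $Z_i$ we have
\begin{equation}\label{E:Sides}
\delta_{Z_i}(g,Z_{i-1})\leqslant\theta\quad(g\in w^-),\qquad
\delta_{Z_i}(g,Z_{i+1})\leqslant\theta\quad(g\in w^+).
\end{equation}
So if $w$ separates $g$ from $g'$, then all its interior terms lie in $\Omega(g,g')$. In particular the two sides are disjoint, which implies that $<$ is transitive. Reversing a wall exchanges its sides.

\begin{lemma}\label{L:Walls}
Let $v,w$ be walls.
\begin{itemize}
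\item[(a)] At least one of the four sets $v^\pm\cap w^\pm$ is empty.
\item[(b)] If $v<w$, then $v$ and $w$ have no interior term in common.
\item[(c)] If $g\Sigma$ and $g'\Sigma$ have a common member, then no wall separates $g$ from $g'$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $Z$ be an interior term of $w$, and let $Z_i$ be an interior term of $v$ which crosses it. After reversing $v$ if necessary, $\delta_{Z_i}(Z_{i-1},Z)\geqslant5\theta/2$. For $g\in v^-$, \eqref{E:Sides} then gives $\delta_{Z_i}(g,Z)>\theta$, so $\delta_Z(g,Z_i)\leqslant\theta$ by \eqref{E:Behr}. Hence $\delta_Z(g,g')\leqslant2\theta$ for all $g,g'\in v^-$. It follows that $v^-$ cannot meet both sides of $w$.

(b) Suppose that $Z$ is an interior term of both walls. By \eqref{E:Sides} and Theorem~\ref{T:Twisting}(a), a large power of $T_Z$ lies in neither $v^+$ nor $w^-$.

(c) Any wall has an interior term $Z$ which crosses the common member. For this term, $\delta_Z(g,g')\leqslant2M<3\theta$.
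\end{proof}

\subsection{A hyperbolic metric}

A sequence of walls $w_1<\dots<w_k$ is called \emph{nested}. Let $\rho(g,g')$ be the maximal length of a nested sequence of walls all separating $g$ from $g'$. By Lemma~\ref{L:Walls}(b), it is at most $|\Omega(g,g')|$, and so is finite. The function $\rho$ is symmetric and invariant under left multiplication. Define
\[
D(g,g)=0,\qquad D(g,g')=\rho(g,g')+1\quad\text{for }g\neq g'.
\]

\begin{proposition}\label{P:Hyp}
The function $D$ is a metric on $\Gamma$ satisfying Gromov's four-point condition.
\end{proposition}

\begin{proof}
Let $w_1<\dots<w_k$ be nested and let $e\in\Gamma$. If $i$ is the first index with $e\notin w_i^+$, then $e\in w_j^-$ for all $j>i$. So after deleting at most one wall, $e$ lies on the positive side of an initial segment of the sequence, and on the negative side of the rest. This gives $\rho(g,g')\leqslant\rho(g,e)+\rho(e,g')+1$. Hence $D$ is a metric.

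Next we glue sequences. Let $\alpha,\beta$ be nested sequences separating $g$ from $g'$. Suppose that some $e$ lies on the positive side of all walls of $\alpha$, and on the negative side of all walls of $\beta$. We claim that
\begin{equation}\label{E:Glue}
\rho(g,g')\geqslant|\alpha|+|\beta|-2.
\end{equation}
We may assume that both have length at least $2$. Let $v<v'$ be the last two walls of $\alpha$, and $w'<w$ the first two walls of $\beta$. An element outside $v^+\cup w^-$ would lie in $(v')^-\cap(w')^+$. The other three intersections of sides of $v'$ and $w'$ contain $g$, $e$ and $g'$ respectively, so this would contradict Lemma~\ref{L:Walls}(a). Thus $v<w$. Deleting $v'$ and $w'$ and concatenating proves \eqref{E:Glue}.

Now take $g_1,g_2,g_3,g_4\in\Gamma$. Choose nested sequences $\alpha$ and $\beta$ realizing $\rho(g_1,g_2)$ and $\rho(g_3,g_4)$. After deleting at most two walls from each, every remaining wall partitions the four elements between its sides. We can then write
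\[
\alpha=\alpha_1\alpha_0\alpha_2,\qquad\beta=\beta_3\beta_0\beta_4.
\]
Here a segment with index $i\neq0$ separates $g_i$ from the other three elements, and all walls of $\alpha_0$ induce the same partition into two pairs, as do all walls of $\beta_0$. If both middle segments are non-empty, their partitions agree by Lemma~\ref{L:Walls}(a). Exchanging $g_3$ and $g_4$ if necessary, we may assume that every middle wall separates $g_1,g_3$ from $g_2,g_4$.

Apply \eqref{E:Glue} to $\alpha_1\alpha_0$ and $\beta_4$ with $e=g_2$, and then to $\beta_3\beta_0$ and $\alpha_2$ with $e=g_4$. Adding the two inequalities gives
\[
\rho(g_1,g_2)+\rho(g_3,g_4)\leqslant\rho(g_1,g_4)+\rho(g_3,g_2)+8.
\]
The four-point condition for $D$ follows.
\end{proof}

Let $E$ be the injective hull of $(\Gamma,D)$. It is a geodesic hyperbolic space with an isometric action of $\Gamma$. We use $1\in\Gamma$ as base point.

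\subsection{An explicit axis}

Choose a closed walk $a_1,\dots,a_p$ in the crossing graph of $\Sigma$ which visits every vertex, and extend it periodically to $\Z$. Let $N=5\theta+M$, and define, for $i\in\Z$,
\[
g_0=1,\qquad g_i=g_{i-1}T_{S_{a_i}}^N,\qquad C_i=g_iS_{a_i}=g_{i-1}S_{a_i}.
\]
Our special element is
\[
x=g_p=T_{S_{a_1}}^N\cdots T_{S_{a_p}}^N.
\]
Note that $xg_i=g_{i+p}$ and $xC_i=C_{i+p}$. Also, $g_i\Sigma$ contains both $C_i$ and $C_{i+1}$.

\begin{lemma}\label{L:Axis}
\begin{itemize}
\item[(a)] The sequence $(C_i)_{i\in\Z}$ is a chain.
\item[(b)] Every sphere of $\OO$ crosses one of $C_1,\dots,C_p$.
\item[(c)] An element of $\Gamma$ which fixes $C_1,\dots,C_p$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consecutive terms cross, by the choice of the walk. Applying $g_{i-1}^{-1}$ gives
\[
\delta_{C_i}(C_{i-1},C_{i+1})=\delta_{S_{a_i}}\bigl(S_{a_{i-1}},T_{S_{a_i}}^NS_{a_{i+1}}\bigr)\geqslant N-M=5\theta.
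\]

(b) Suppose that $Z$ crosses none of them. It is not one of them, since it would then cross a neighbor in the list. So it is orthogonal to all of them. If $g_{i-1}$ fixes $Z$, then $Z$ is orthogonal to $g_{i-1}^{-1}C_i=S_{a_i}$, and so $g_i$ fixes $Z$ too. By induction $Z$ is orthogonal to all of $\Sigma$, which is impossible.

(c) Let $g$ fix them all. If $g$ commutes with $g_{i-1}$, then it fixes $g_{i-1}^{-1}C_i=S_{a_i}$, and hence commutes with $g_i$. By induction $g$ fixes every member of $\Sigma$. It therefore commutes with the generators of $\Gamma$, and fixes $\OO=\Gamma\cdot\Sigma$ pointwise.
\end{proof}

\begin{proposition}\label{P:Lox}
For $j\in\Z$, let $w_j=x^{2j}(C_0,\dots,C_{p+1})$. For every $L\geqslant1$, the sequence $w_0,\dots,w_{L-1}$ is a nested sequence of walls separating $1$ from $x^{2L}$. In particular $\rho(1,x^{2L})\geqslant L$, and $x$ acts loxodromically on $E$.
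\end{proposition}

\begin{proof}
The $w_j$ are walls by Lemma~\ref{L:Axis}. If $g\notin w_0^+$, then $\delta_{C_p}(g,C_{p+1})>\theta$. By \eqref{E:Behr} and \eqref{E:Prop}, we get $\delta_{C_i}(g,C_{i-1})\leqslant\theta$ for all $i>p$. Taking $i=2p+1$ shows that $g\in w_1^-$. Thus $w_0<w_1$, and by translation $w_j<w_{j+1}$.

Both $C_0$ and $C_1$ belong to $\Sigma$, so $\delta_{C_1}(1,C_0)$ and $\delta_{C_0}(1,C_1)$ are at most $M$. Using \eqref{E:Prop} in both directions, we find that $1\in w_j^-$ for $j\geqslant0$ and $1\in w_j^+$ for $j<0$. Translating the second statement gives $x^{2L}\in w_j^+$ for $j<L$.
\end{proof}

\section{Acylindrical hyperbolicity}\label{S:AH}

\subsection{Twist groups}

\begin{proposition}\label{P:WPD}
The element $x$ is WPD for the action of $\Gamma$ on $E$.
\end{proposition}

\begin{proof}
Fix an integer $\kappa\geqslant0$, and let $L=2\kappa+3$. Suppose that
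\[
D(1,g)\leqslant\kappa\qquad\text{and}\qquad D(x^{2L},gx^{2L})\leqslant\kappa.
\]
By Proposition~\ref{P:Lox}, the nested walls $gw_0<\dots<gw_{2\kappa+2}$ separate $g$ from $gx^{2L}$. Let $v=gw_{\kappa+1}$ be the middle one.

If $1\notin v^-$, then the first $\kappa+1$ walls separate $g$ from $1$, which is impossible. If $x^{2L}\notin v^+$, then the last $\kappa+1$ walls separate $x^{2L}$ from $gx^{2L}$, which is also impossible. Hence $v$ separates $1$ from $x^{2L}$.

Its interior terms $gx^{2\kappa+2}C_1,\dots,gx^{2\kappa+2}C_p$ therefore belong to the finite set $\Omega(1,x^{2L})$. By Lemma~\ref{L:Axis}(c), they determine $g$. So there are at most $|\Omega(1,x^{2L})|^p$ possibilities for $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
The twist $T_{S_1}$ has infinite order in $\Gamma$ by Theorem~\ref{T:Twisting}(a). It has bounded orbits in $E$ by Lemma~\ref{L:Walls}(c), so it shares no non-trivial power with $x$. Thus $\Gamma$ is not virtually cyclic. By Propositions~\ref{P:Lox} and~\ref{P:WPD} and Osin's theorem, it is acylindrically hyperbolic.

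Next we check that $T_Z^k\neq T_{Z'}^k$ in $\Gamma$ whenever $Z\neq Z'$ in $\OO$ and $k\neq0$. If $Z$ and $Z'$ cross, then only the second element fixes $Z'$. If they are orthogonal, choose $X\in\OO$ crossing $Z$. Then $\delta_Z(X,T_Z^{7k}X)\geqslant7$, whereas $\delta_Z(X,T_{Z'}^{7k}X)\leqslant6$ by Lemma~\ref{L:Orth}.

Since $gT_Z^kg^{-1}=T_{gZ}^k$, an element of $\Gamma$ which commutes with a non-zero power of each $T_Z$ must be trivial. This applies to central elements, and to the elements of any finite normal subgroup.

Finally, an element of the kernel of $G\to\Gamma$ fixes each $S_a$ up to shift. It thus commutes with each $T_{S_a}$ on objects, and lies in $Z(G)$. Conversely, $Z(G)$ maps into the center of $\Gamma$, which is trivial. Hence $\Gamma=G/Z(G)$.
\end{proof}

\subsection{Braid groups of singularities}

Let $f$ be an isolated hypersurface singularity in $d+1$ variables, with Milnor number $\mu\geqslant2$. Adding the square of a new variable changes neither $\mu$ nor the discriminant, so it does not change $B_f$. We may therefore suppose $d\geqslant2$, and increase $d$ as we please.

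The Milnor fiber $F$ is a simply connected exact symplectic manifold of real dimension $2d$, with trivial first Chern class. A distinguished system of paths gives Lagrangian vanishing spheres $V_1,\dots,V_\mu\subset F$ and corresponding meridians $t_1,\dots,t_\mu\in B_f$. We use the following known facts, with Floer cohomology taken over $\mathbb C$.

\begin{itemize}
\item[(F1)] The meridians $t_i$ generate $B_f$. The graph which joins $i$ and $j$ when the intersection number $V_i\cdot V_j$ is non-zero is connected \cite{AGV,Gabrielov}.

\item[(F2)] Parallel transport gives a homomorphism from $B_f$ to the symplectic mapping class group of $F$. It sends $t_i$ to the Dehn twist along $V_i$; see \cite{KS,Keating} and \cite[Section 16]{SeidelBook}.

\item[(F3)] A Lagrangian sphere in $F$ defines an object of the derived Fukaya category. Up to isomorphism and shift, this object depends only on the Hamiltonian isotopy class. The Dehn twist along $V_i$ acts on these objects as $T_{V_i}$ \cite[Section 17]{SeidelBook}.

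\item[(F4)] Adding squares leaves unchanged the directed $A_\infty$ category $\mathcal A$ of the vanishing spheres. In particular it preserves the graded spaces $HF^*(V_i,V_j)$ for $i<j$. After at least two squares have been added, the full subcategory on the $V_i$ is quasi-isomorphic to the trivial extension $\mathcal A\oplus\mathcal A^\vee[-d]$ \cite{SeidelSusp}. The triangulated category which it generates is therefore $d$-Calabi-Yau.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{T:Sing}]
Shift the gradings of $V_2,\dots,V_\mu$ in turn, so that $HF^*(V_i,V_j)$ lies in positive degrees whenever $i<j$. Let $b$ be the largest degree which occurs. Now add at least two squares, and enough of them to have $d>b$.

By (F4), the spaces $HF^*(V_i,V_j)$ with $i<j$ still lie in degrees between $1$ and $b$. By duality, those with $i>j$ lie in degrees between $d-b$ and $d-1$. So all morphisms between distinct $V_i$ have positive degree. In particular the $V_i$ define distinct spheres.

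Let $\CC$ be the triangulated category generated by the $V_i$. By Example~\ref{Ex:Simple}(a), they are admissible. The Euler characteristic of $HF^*(V_i,V_j)$ is $\pm V_i\cdot V_j$, so by (F1) they form a connected configuration. Let $\OO$ and $\Gamma$ be as in Section~\ref{S:Lox}.

By (F3), each element of $\OO$ is represented by a Lagrangian sphere. By (F2) and (F3), a word in the $t_i$ which is trivial in $B_f$ gives a word in the $T_{V_i}$ which fixes every element of $\OO$. Thus $t_i\mapsto T_{V_i}$ defines a surjection $B_f\to\Gamma$.

The group $\Gamma$ is acylindrically hyperbolic by Theorem~\ref{T:Main}, and the twists have infinite order in it. SQ-universality passes from a quotient to the group, and homogeneous quasimorphisms pull back injectively along a surjection.
\end{proof}

The same conclusion holds for the analogue of the pure Artin-Tits group. This may be compared with the theorem of Carlson and Toledo \cite{CT} on monodromy kernels of projective hypersurfaces.

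\begin{corollary}
Let $f$ be as in Theorem~\ref{T:Sing}, with an odd number of variables. The kernel of the action of $B_f$ on the homology of the Milnor fiber has an acylindrically hyperbolic quotient.
\end{corollary}

\begin{proof}
By the Picard-Lefschetz formula, each meridian acts as a reflection. So the kernel contains $t_1^2$. Its image in $\Gamma$ is then an infinite normal subgroup, and hence is acylindrically hyperbolic.
\end{proof}

\section{Genericity in twist groups}\label{S:Generic}

Let $G$ be the twist group of a connected configuration, and let $\Gamma=G/Z(G)$. By analogy with pseudo-Anosov mapping classes, call $g\in\Gamma$ \emph{fully irreducible} if no non-zero power of $g$ fixes a sphere of $\OO$. For a singularity, this says that no vanishing sphere is periodic, even up to isomorphism and shift in the Fukaya category.

\begin{proposition}
Fix any finite generating set of $\Gamma$. Choose $g$ either by a simple random walk of length $R$, or uniformly in the ball of radius $R$ of the Cayley graph. The probability that $g$ is fully irreducible and has virtually cyclic centralizer tends to $1$ as $R\to\infty$.
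\end{proposition}

\begin{proof}
Consider a finitely generated group which is not virtually cyclic and which acts on a hyperbolic space with a loxodromic WPD element. In such a group, loxodromic WPD elements are generic in both senses. This is due to Sisto \cite{Sisto} for random walks and to Choi \cite{Choi} for balls; see Ding and Yang \cite{DY} for exponential convergence in balls. By Section~\ref{S:AH}, these results apply to the action of $\Gamma$ on $E$.

A loxodromic WPD element has virtually cyclic centralizer \cite{BF,DGO}. It is also fully irreducible. Indeed, suppose that $g^k$ fixes a sphere $Z\in e\Sigma$, where $e\in\Gamma$ and $k\neq0$. Then $\rho(e,g^{kj}e)=0$ for all $j$ by Lemma~\ref{L:Walls}(c), so $g$ is not loxodromic.
\end{proof}

\end{document}
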